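# The free boundary of steady inviscid flow with vorticity: uniqueness of Stokes waves and solitary waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Stokes wave with given vorticity function and mass flux is uniquely determined by the fluid speeds at its crest and trough. A solitary wave is determined by the speed at its crest alone. There is no restriction on the amplitude or on the sign or size of the vorticity, and extreme waves with a $120^\circ$ corner are included. The regular Stokes waves form a real-analytic surface on which the two speeds are global coordinates. For irrotational flow we determine this surface completely, and we show that Nekrasov's equation has exactly one positive solution for each $\mu\in(3,\infty]$. The main argument follows the nodal domains of the difference of two waves, aligned once at their crests and once at their troughs.

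**Contents.** 1. Introduction and Main Results. 2. Preliminaries. 3. Nodal domains of the difference of two waves. 4. Nodal domains near the degenerate points. 5. Uniqueness. 6. The set of waves of finite depth. 7. Deep water and Nekrasov's equation.

## 1. Introduction and Main Results

This paper concerns the semilinear Bernoulli-type problem

$$
\begin{cases}
\Delta\psi=-f(\psi) & \text{in } \Omega=\{-d<y<\eta(x)\},\\
\psi=0,\quad |\nabla\psi|^2=-y & \text{on } y=\eta(x),\\
\psi=m & \text{on } y=-d,
\end{cases}\tag{1.1}
$$

which describes steady two-dimensional gravity waves. The vorticity function $f$ and the mass flux $m>0$ are given. The stream function $\psi$, the free surface $\eta$, the total head $d$ and the wavelength are unknown. Gravity is normalized to $1/2$. A free boundary point is *non-degenerate* if $y<0$, and is a *degenerate* or *stagnation* point if $y=0$.

We first recall what is known locally and globally. Definitions follow in Subsection 1.3, and the theorems are stated in Subsection 1.4.

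### 1.1. Local theory of the free boundary

Near non-degenerate points, flat free boundaries are smooth by the work of Alt and Caffarelli [AC] and De Silva [DS]. Du and Yang [DY] proved regularity for minimizers of the axisymmetric problem with vorticity.

At a stagnant crest, Stokes predicted a corner of $120^\circ$. For $f=0$ this was proved by Amick, Fraenkel and Toland [AFT] and by Plotnikov [P1], and in greater generality by Vărvărucă and Weiss [VW1]. Flows with vorticity are treated in [V, VW2, DHP, DPY].

These results describe one wave near one point. They do not say how many waves there are.

### 1.2. The uniqueness problem for steady waves

Large waves are constructed by global bifurcation. For $f=0$ this was done by Keady and Norbury [KN], Toland [T1], and Amick and Toland [AT]. With vorticity it was done by Constantin and Strauss [CS1] and Wheeler [W]. The method produces a connected set of waves, and even a path [BDT]. It does not exclude branching, or further waves disconnected from the small ones.

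The classical form of the question concerns Nekrasov's equation for deep water (see [T2]):

$$
\vartheta(s)=\frac1{3\pi}\int_0^\pi\log\left|\frac{\sin\frac{s+t}2}{\sin\frac{s-t}2}\right|\,\frac{\sin\vartheta(t)}{\mu^{-1}+\int_0^t\sin\vartheta}\,dt .\tag{1.2}
$$

A *positive solution* is one with $0<\vartheta<\pi/2$ on $(0,\pi)$. The value $\mu=\infty$ corresponds to the highest wave. Kobayashi gave computer-assisted proofs of uniqueness for $3<\mu\le170$ [K1] and for $\mu=\infty$ [K2]. With vorticity, Kozlov, Kuznetsov and Lokharu [KKL] parametrized the waves whose total head is close to critical. To our knowledge, there has been no uniqueness theorem covering all amplitudes, even for $f=0$.

The obvious parameters cannot work. Plotnikov [P2] showed that different solitary waves can have the same Froude number, and that the Morse index is unbounded along the branch. This is caused by oscillations near an almost stagnant crest [LF]. Our main observation is that these oscillations disappear from the difference of two waves whose crests have the same speed.

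We use the divergence form of the height equation from [CS2] and a local version of the sliding method [BN]. The description of planar nodal sets is the one used for Steklov problems by Alessandrini and Magnanini [AM]. The integral identity in Section 7 was suggested by the theorem of Frank, Lenzmann and Silvestre [FLS] on radial solutions of nonlocal equations that vanish at the origin.

### 1.3. Assumptions, notations and definitions

Let $f\in C^{1,\beta}([0,m])$ and $F(t)=\int_0^tf$. The functions $\eta$ and $\psi$ are assumed continuous. Away from stagnation points of the surface, they are assumed to be $C^{3,\beta}$ up to the boundary, with $\psi_y<0$. Thus there are no critical layers.

The *height function* $h$ is defined on $\mathbb R\times[-m,0]$ by
$$\psi(x,h(x,p))=-p .$$
The solutions independent of $x$ are the *laminar flows*

$$
H(p;\lambda)=-\lambda-\int_p^0\big(\lambda-2F(-t)\big)^{-1/2}dt,\qquad \lambda>2\max F.\tag{1.3}
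$$

**Definition 1.1 (Waves).** A *Stokes wave* is a solution that is even and $2L$-periodic in $x$, with $\eta$ strictly decreasing on $[0,L]$. Its *crest speed* and *trough speed* are
$$q_c=\sqrt{-\eta(0)},\qquad q_t=\sqrt{-\eta(L)}.$$
A *solitary wave* is an even solution with $\eta$ strictly decreasing on $[0,\infty)$, such that $h-H$ and $\nabla(h-H)$ tend uniformly to zero as $x\to\infty$ for some laminar flow $H$. Its crest speed is defined in the same way.

Let $h_0$ be the height function of the Stokes corner flow
$$\psi_0=\tfrac{\sqrt2}{3}r^{3/2}\cos\tfrac{3\alpha}2,\qquad (x,y)=(r\sin\alpha,-r\cos\alpha),\quad |\alpha|\le\tfrac\pi3 .$$

**Definition 1.2 (Regular and extreme waves).** A wave is *regular* if $q_c>0$. It is *extreme* if $q_c=0$ and

$$
s^{-1}h(sx,s^{3/2}p)\to h_0(x,p)\quad\text{in } C^1_{\rm loc}(\{p\le0\}\setminus\{0\})\quad\text{as } s\to0 .\tag{1.4}
$$

All waves below are regular or extreme.

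**Remark 1.1.** Condition (1.4) says that the crest is a $120^\circ$ corner. The flatness theorem of [DS] upgrades uniform convergence of the blow-up to $C^1$ convergence. For $f=0$, (1.4) therefore holds at every stagnant crest [AFT, P1, VW1]. For general $f$, the alternative is a horizontally flat crest [V, VW2], which we do not treat. Regular solitary waves are automatically symmetric and monotone [KLW].

By *deep water* we mean $f=0$ and $m=d=\infty$, with $\nabla\psi\to(0,-c)$ as $y\to-\infty$ for an unknown $c>0$. This problem is invariant under $(x,y,\psi)\mapsto(sx,sy,s^{3/2}\psi)$, which multiplies all speeds by $s^{1/2}$.

### 1.4. Plan of the paper and main results

Section 2 collects facts about the height equation. Section 3 shows that a positive and a negative nodal domain of the difference of two waves leave a common crest or trough and escape from it. Section 4 supplies the local analysis needed at a Stokes corner. Theorems 1.1 and 1.2 are proved in Section 5, Theorem 1.3 in Section 6, and Theorem 1.4 in Section 7.

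**Theorem 1.1.** *Fix $f$ and $m$. Two Stokes waves with the same crest speed and the same trough speed coincide. The same holds in deep water.*

The wavelengths and the total heads are not assumed to be equal.

**Theorem 1.2.** *Fix $f$ and $m$. Two solitary waves with the same crest speed coincide. In particular, there is at most one extreme solitary wave.*

**Theorem 1.3.** *Let $m<\infty$, and let $\mathcal U$ be the set of pairs $(q_c,q_t)$ of regular Stokes waves.*

1. *The set $\mathcal U$ is open, and the wave depends real-analytically on $(q_c,q_t)\in\mathcal U$.*
2. *Let $f=0$ and $q_*=(m/2)^{1/3}$. There is exactly one solitary wave for each $q_c\in[0,q_*)$, and none for $q_c\ge q_*$. If $Q(q_c)$ is its speed at infinity, then*
$$\mathcal U=\{(q_c,q_t):\ 0<q_c<q_*,\ \ q_c<q_t<Q(q_c)\}.$$

**Theorem 1.4.** *In deep water there is, up to scaling, exactly one Stokes wave for each value of $q_c/q_t\in[0,1)$. Equation (1.2) has exactly one positive solution for each $\mu\in(3,\infty]$. This solution is real-analytic in $\mu<\infty$, and $q_c/q_t$ is a strictly decreasing function of $\mu$.*

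**Remark 1.2.** The branch of Keady and Norbury therefore contains every regular Stokes wave on deep water. It has no turning points in $\mu$ and no secondary bifurcations of Stokes waves with the same period. Subharmonic bifurcations [BDT] lead to waves with several crests per period, which are outside Definition 1.1.

## 2. Preliminaries

Let $\Phi(\xi)=(1+\xi_1^2)/(2\xi_2)$ for $\xi_2>0$. Its Hessian is positive definite, and
$$\nabla\Phi(\nabla h)=\big(\psi_x,-\tfrac12|\nabla\psi|^2\big).$$
Hence (1.1) is equivalent to

$$
\operatorname{div}\nabla\Phi(\nabla h)=-f(-p),\qquad \Phi_{\xi_2}(\nabla h)=\tfrac12h\ \text{ on } p=0,\qquad h=-d\ \text{ on } p=-m.\tag{2.1}
$$

This problem is invariant under translations and reflections in $x$. The difference $w=h^1-h^2$ of two solutions, with possibly different $d$, satisfies

$$
\operatorname{div}(A\nabla w)=0,\qquad (A\nabla w)\cdot e_2=\tfrac12w\ \text{ on } p=0,\qquad w=b\ \text{ on } p=-m,\tag{2.2}
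$$

where $b$ is a constant and
$$A=\int_0^1D^2\Phi\big(t\nabla h^1+(1-t)\nabla h^2\big)\,dt .$$
The matrix $A$ is symmetric, $C^1$ and locally uniformly elliptic away from stagnation points. The strong maximum principle and Hopf's lemma give two facts.

* **(M1)** If $w$ has a local extremum at an interior point, then $w$ is constant near that point.
* **(M2)** If $w\ge0$ near a non-degenerate point of $\{p=0\}$ and vanishes at that point, then $w=0$ near it.

In deep water, Fourier expansion gives $h=p/c+\mathrm{const}+o(1)$ uniformly as $p\to-\infty$. So $w$ tends uniformly to a limit $b\in[-\infty,\infty]$, which is unchanged if $h^1$ or $h^2$ is translated. We add the line $p=-\infty$ to the strip and set $w=b$ there.

**Lemma 2.1 (Monotone streamlines).** *For every $p>-m$, the function $h(\cdot,p)$ is strictly decreasing on $[0,L]$. For a solitary wave, $L=\infty$.*

*Proof.* Let $0<a<L$ and consider $h(x,p)-h(2a-x,p)$ for $a-L<x<a$. This function is positive for $p=0$, and it vanishes on the rest of the boundary, including at infinity. By (M1) it is positive for $p>-m$. $\square$

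**Lemma 2.2 (Local nodal structure).** *Let $w\not\equiv0$ solve (2.2). Then $w$ does not vanish on any open set. Let $z$ be a zero of $w$ with $-m<p\le0$ that is not a stagnation point of either solution. Then:*

1. *$z$ has arbitrarily small neighborhoods in which $\{w\ne0\}$ has finitely many components;*
2. *$z$ is the endpoint of a path on which $w>0$, and of a path on which $w<0$.*

*Proof.* We use the Bers–Nirenberg representation [AIM, Chapter 16]. In a disk, a nonconstant solution of a uniformly elliptic equation $\operatorname{div}(A\nabla u)=0$ with measurable coefficients is a harmonic function composed with a homeomorphism. This proves the first assertion, and also (1) and (2) at interior points.

Now let $z$ lie on $p=0$. On a small half-disk around $z$, the quadratic form of (2.2) is coercive on functions vanishing on the circular boundary. So there is a solution $\varphi\ge1$ of the first two equations in (2.2) that equals $1$ on that boundary. The quotient $u=w/\varphi$ solves $\operatorname{div}(\varphi^2A\nabla u)=0$ with zero conormal derivative on $p=0$. Reflect $u$ evenly across $p=0$, apply the representation, and fold the resulting paths back into $\{p\le0\}$. $\square$

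**Lemma 2.3 (Supercriticality).** *Let $h$ solve (2.1) and converge in $C^1$ to a laminar flow $H$ as $x\to\infty$. Suppose that $h-H$ has a strict sign for large $x$ and $p>-m$. Then*
$$\int_{-m}^0H_p^3\,dp\le2 .$$

*Proof.* For large $x$, the function $|h-H|$ is a positive solution of (2.2). By Jacobi's identity,
$$\int A\nabla\zeta\cdot\nabla\zeta\ \ge\ \frac12\int\zeta(x,0)^2dx$$
for all test functions $\zeta$ supported there and vanishing on the bottom. As $x\to\infty$, we have $A\to\operatorname{diag}(H_p^{-1},H_p^{-3})$. Translate $\zeta$ to infinity. Then take $\zeta=\zeta_1(\varepsilon x)\int_{-m}^pH_p^3$ with $\zeta_1\in C_c^\infty(\mathbb R)$, and let $\varepsilon\to0$. $\square$

## 3. Nodal domains of the difference of two waves

In this section $h^1$ and $h^2$ are translates of waves, and $w=h^1-h^2$. We assume the following.

* Both functions are even in $x$.
* For each $p>-m$, both are strictly decreasing in $x\in[0,\ell]$, or both are strictly increasing.
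* $w\not\equiv0$ and $w(O)=0$, where $O=(0,0)$.

Let $R=[0,\ell]\times[-m,0]$. We denote its top by $T$, its bottom by $B$, and its vertical sides by $S_0$ and $S_\ell$. Stagnation points can occur only at the two upper corners.

For two solitary waves we take $\ell=\infty$ and add the side $x=\infty$. In every case $R$ is a closed topological square on which $w$ is continuous. A *nodal domain* is a component of $\{w\neq0\}$ in $R$. It is relatively open, and it may contain points of $\partial R$.

**Lemma 3.1 (Two maximum principles).** *Let $D$ be a nodal domain.*

1. *$D$ meets $T\cup S_\ell\cup B$.*
2. *If $\overline D$ is bounded and does not meet $B$, then $D$ meets $S_0\cup S_\ell$.*

*Proof.* (1) Suppose not. Since $w$ is even, points of $S_0$ are interior points for (2.2). By (M1), the set where $|w|$ attains its maximum over $\overline D$ is open and closed in $D$. So $w$ is a nonzero constant on $D$. This is impossible, because $w=0$ on $\overline D\setminus D$.

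(2) Suppose that $D$ meets neither side. Evenness is not used in this part. After exchanging $h^1$ with $h^2$ and reversing $x$ if necessary, we may assume that $w>0$ in $D$ and that both functions decrease in $x$.

Given $(x,p)\in D$, let $x'>x$ be the first point with $w(x',p)=0$. Then
$$h^1(x,p)>h^2(x,p)>h^2(x',p)=h^1(x',p).$$
Hence there is a unique $t=t(x,p)\in(0,x'-x)$ such that
$$h^1(x+t,p)=h^2(x,p).$$
By strict monotonicity, $t$ extends continuously to $\overline D$, with $t=0$ on $\overline D\setminus D$.

Let $t_*>0$ be the maximum of $t$, attained at $(x_*,p_*)\in D$. Since $0<x_*<x_*+t_*<\ell$, no stagnation point is involved. Near $(x_*,p_*)$, the function
$$h^2(x,p)-h^1(x+t_*,p)$$
is a nonnegative difference of two solutions, and it vanishes at $(x_*,p_*)$. By (M1) or (M2), it vanishes nearby. Thus $\{t=t_*\}$ is open and closed in $D$, which contradicts $t=0$ on $\overline D\setminus D$. $\square$

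**Lemma 3.2 (Both signs reach the corner).** *The corner $O$ is the endpoint of a path in $R$ on which $w>0$, and of a path in $R$ on which $w<0$.*

If $O$ is non-degenerate, this follows from Lemma 2.2 by folding the paths into $\{x\ge0\}$. The degenerate case is proved in Section 4.

Let $D^+$ and $D^-$ be the nodal domains containing these paths. Each point of $D^\pm\cap\partial R$ can be joined to $O$ by a *crosscut*, that is, a simple arc lying in $D^\pm\cap\operatorname{int}R$ except for its endpoints.

**Proposition 3.3 (Escape).** *If $\ell<\infty$, then both $D^+$ and $D^-$ meet $S_\ell\cup B$. If $\ell=\infty$, then one of them meets $S_\ell\cup B$, and so does the closure of the other.*

*Proof.* **Step I. The two domains cannot both meet $T$.** Otherwise, take a crosscut in each of them from $O$ to a point of $T$ with $0<x<\ell$. The crosscut with the larger endpoint bounds, together with a segment of $T$, a region that contains the other endpoint. This region therefore contains the whole of the other domain. That domain is then bounded, stays away from $B$, and meets neither side. This contradicts Lemma 3.1(2).

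**Step II.** Let $D_0$ be one of the two domains that does not meet $T$, and let $D_1$ be the other. By Lemma 3.1(1), $D_0$ contains a crosscut from $O$ to $S_\ell\cup B$. It divides $R$ into an upper part containing $T\setminus\{O\}$ and a lower part containing $S_0\setminus\{O\}$.

If $D_1$ lies in the lower part, it misses $T$. Lemma 3.1(1) then shows that it meets $S_\ell\cup B$.

If $D_1$ lies in the upper part, it misses $S_0$. When $\ell=\infty$, Lemma 3.1(2) shows that $\overline{D_1}$ meets $S_\ell\cup B$. When $\ell<\infty$, we have $\overline{D_1}\cap B=\varnothing$. Indeed, either the crosscut ends above $B$ and separates $D_1$ from $B$, or it ends on $B$ and $b$ has the strict sign of $D_0$. Lemma 3.1(2) now shows that $D_1$ meets $S_\ell$. $\square$

## 4. Nodal domains near the degenerate points

Here we prove Lemma 3.2 when $O$ is a Stokes corner of both waves. Write
$$(x,h_0(x,p))=(r\sin\alpha,-r\cos\alpha).$$
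This identifies the punctured quadrant $\{x\ge0,\ p\le0\}\setminus\{O\}$ with the sector
$$\Sigma=\{r>0,\ 0\le\alpha\le\pi/3\}.$$
The map $\delta_s(x,p)=(sx,s^{3/2}p)$ becomes dilation by $s$.

The function $w\circ\delta_s$ solves the first two equations of (2.2) with a matrix $A_s$. By (1.4), $A_s\to D^2\Phi(\nabla h_0)$ locally uniformly in $\Sigma$. In the variables $(x,y)$, the quadratic form of the limit problem is
$$\int_\Sigma\psi_{0,y}^2\,|\nabla w|^2\,dx\,dy-\frac12\int_{\alpha=\pi/3}w^2\,dx,\qquad \psi_{0,y}^2=\frac r2\cos^2\frac\alpha2 .$$
Its boundary condition on $\alpha=\pi/3$ is $w_\alpha=\frac2{\sqrt3}w$. The function $r^{1/2}\cos(\alpha/2)$ is harmonic. So the substitution $v=r^{1/2}\cos(\alpha/2)\,w$ turns the limit problem into

$$
\Delta v=0,\qquad v_\alpha=0\ \text{ on }\alpha=0,\qquad v_\alpha=\tfrac{\sqrt3}2\,v\ \text{ on }\alpha=\tfrac\pi3.\tag{4.1}
$$

**Lemma 4.1.** *Let $v\in C(\Sigma)$ satisfy $|v|\le r^{1/4}$ and solve (4.1) in $\{v\neq0\}$.*

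1. *Every component of $\{v\ne0\}$ meets both edges of $\Sigma$.*
2. *If $v$ solves (4.1) in all of $\Sigma\cap\{r<\varepsilon\}$, then $v\equiv0$ there.*

*Proof.* (1) Let $E$ be a component that misses one edge. For $\nu\in\{\frac18,\frac38\}$, put
$$
g_\nu=\begin{cases} r^\nu\cos\nu\alpha&\text{if } E \text{ misses }\{\alpha=\pi/3\},\\ r^\nu\sin\nu(\alpha+\varepsilon_0)&\text{if } E \text{ misses only }\{\alpha=0\}.\end{cases}
$$
Since $\nu\cot(\nu\pi/3)>\sqrt3/2$, in the second case we have $\partial_\alpha g_\nu>\frac{\sqrt3}2g_\nu$ on $\alpha=\pi/3$ for small $\varepsilon_0>0$.

The function $g=g_{1/8}+g_{3/8}$ is positive and harmonic, and $|v|/g\to0$ as $r\to0$ or $r\to\infty$. So $|v|/g$ attains a positive maximum in $E$. This contradicts the strong maximum principle and Hopf's lemma.

(2) Expand $v$ in the eigenfunctions of $-\partial_\alpha^2$ with the boundary conditions in (4.1). The first eigenvalue is negative, as one sees by testing with a constant. Its coefficient is periodic in $\log r$ and tends to zero with $r$, so it vanishes.

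By interlacing with the Dirichlet condition at $\pi/3$, the other eigenvalues are $\nu_k^2$ with $\nu_k\ge3/2$. Their eigenfunctions $\cos\nu_k\alpha$ change sign, and their coefficients are multiples of $r^{\nu_k}$. If $v\not\equiv0$ near the vertex, the leading term gives two segments from the vertex on which $v$ has opposite signs.

By (1), both components containing these segments meet the edge $\alpha=\pi/3$. As in Step I of Proposition 3.3, one of them is then enclosed by a crosscut of the other, and it misses the edge $\alpha=0$. This contradicts (1). $\square$

**Lemma 4.2.** *There is $r_0>0$ such that no nodal domain of $w$ is contained in $\{r<r_0\}$. Moreover, $w$ takes both signs in every neighborhood of $O$.*

*Proof.* **Step I.** Suppose there are nodal domains $D_n\subset\{r<\varepsilon_n\}$ with $\varepsilon_n\to0$. Let $K_n$ be the component of $R\setminus D_n$ that contains $R\cap\{r\ge\varepsilon_n\}$, and let $G_n=R\setminus K_n$. Then $K_n$ is a continuum, and $w=0$ on the relative boundary of $G_n$.

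Let $r^{1/4}|w|$ attain its maximum over $\overline{G_n}$ at a point $z_n$ with $r=r_n>0$. Set
$$w_n=\frac{(w\,I_{G_n})\circ\delta_{r_n}}{|w(z_n)|}.$$
Then $|w_n|\le r^{-1/4}$, with equality at a point of $\{r=1\}$.

The functions $w_n$ are locally uniformly Hölder continuous in $\Sigma$. Indeed, $w_n$ solves a locally uniformly elliptic equation on the rescaled $G_n$. It vanishes on the complement, which is a continuum of large diameter and so has uniformly positive capacity density. The interior and boundary Hölder estimates [HKM, Chapter 6] therefore apply. Near the edges of $\Sigma$ we first reflect, as in Lemma 2.2.

A subsequence converges locally uniformly to some $w_\infty\not\equiv0$. The function $v=r^{1/2}\cos(\alpha/2)\,w_\infty$ satisfies the hypotheses of Lemma 4.1. By part (1) of that lemma, there is a compact arc $\gamma\subset\{v\ne0\}$ joining the two edges.

For large $n$, the rescaled $K_n$ misses $\gamma$. It is connected and contains points far away, so it also misses the region between $\gamma$ and the vertex. Hence $v$ solves (4.1) in all of that region. By Lemma 4.1(2) and analyticity, $v$ vanishes there. This contradicts $v\neq0$ on $\gamma$.

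**Step II.** Suppose that $w\ge0$ in $\{r<2\rho\}$ for some small $\rho$. By (M1), (M2) and Lemma 2.2, we have $c:=\min_{r=\rho}w>0$. Let $u=(c-w)^+$ in $\{r<\rho\}$.

Let $\zeta=\zeta_1(r/s)$ be a cutoff function that vanishes for $r<s$ and equals $1$ for $r>2s$. Test (2.2) with $u\zeta^2$. The boundary term is nonnegative, so
$$\int\zeta^2A\nabla u\cdot\nabla u\le4c^2\int A\nabla\zeta\cdot\nabla\zeta=O(s),$$
where the last estimate follows from scaling and the local boundedness of $A_s$. Letting $s\to0$ gives $u=0$. This contradicts $w(O)=0$. The case $w\le0$ is the same. $\square$

*Proof of Lemma 3.2 at a Stokes corner.* Let $U_k=R\cap\{r<2^{-k}r_0\}$. By Lemma 4.2, every component of $\{w>0\}\cap U_k$ reaches the outer boundary of $U_k$. Those that meet $U_{k+1}$ cross the compact curve $r=\frac34\,2^{-k}r_0$. By Lemma 2.2(1), there are finitely many of them.

Since $O\in\overline{\{w>0\}}$, we can therefore choose nested components $V_0\supset V_1\supset\cdots$, with $V_k$ a component of $\{w>0\}\cap U_k$ and $O\in\overline{V_k}$. Pick $z_k\in V_k$ and join $z_k$ to $z_{k+1}$ inside $V_k$. The resulting path tends to $O$. The same construction works for $\{w<0\}$. $\square$

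## 5. Uniqueness

*Proof of Theorem 1.1.* Let $h^1\ne h^2$ be Stokes waves with the same crest and trough speeds, and with half-periods $L_1\le L_2$. On $R=[0,L_1]\times[-m,0]$, consider
$$w(x,p)=h^1(x,p)-h^2(x,p),\qquad \tilde w(x,p)=h^1(x,p)-h^2(x+L_2-L_1,p).$$
The first difference aligns the crests, and the second aligns the troughs. Neither vanishes identically, since $\tilde w\equiv0$ would force $L_1=L_2$ and then $h^1=h^2$. They have the same bottom value $b$. By the hypothesis and Lemma 2.1,

$$
w(O)=0,\qquad \tilde w(O')=0,\qquad w\le\tilde w\ \text{ in } R,\qquad\text{where } O'=(L_1,0).\tag{5.1}
$$

Apply Proposition 3.3 to $w$. It gives an arc $\Gamma$ from $O$ on which $w>0$, except at $O$. This arc ends on the right side of $R$ or on the bottom.

Apply the proposition to $\tilde w$, after the reflection $x\mapsto L_1-x$. It gives an arc $\tilde\Gamma$ from $O'$ on which $\tilde w<0$, except at $O'$. This arc ends on the left side of $R$ or on the bottom.

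By (5.1), the two arcs are disjoint. They cannot both end on the bottom, since that would require both $b>0$ and $b<0$. Consequently the points
$$O,\qquad O',\qquad\text{the end of }\Gamma,\qquad\text{the end of }\tilde\Gamma$$
occur in this cyclic order on $\partial R$. By the Jordan curve theorem, $\Gamma$ and $\tilde\Gamma$ intersect. This is a contradiction. $\square$

*Proof of Theorem 1.2.* Let $h^1\neq h^2$ be solitary waves with the same crest speed. Let $H(\cdot;\lambda_1)$ and $H(\cdot;\lambda_2)$ be their limits at infinity, with $\lambda_1\le\lambda_2$. On $S_\infty\cup B$ we have
$$w=H(p;\lambda_1)-H(p;\lambda_2).$$

If $\lambda_1=\lambda_2$, no nodal domain meets $S_\infty\cup B$. This contradicts Proposition 3.3.

Suppose $\lambda_1<\lambda_2$. Lemmas 2.1 and 2.3 give $\int_{-m}^0H_p(\cdot;\lambda_1)^3\le2$. Hence, for $\lambda>\lambda_1$ and every $p\in[-m,0]$,
$$\partial_\lambda H(p;\lambda)=-1+\frac12\int_p^0\big(\lambda-2F(-t)\big)^{-3/2}dt<0 .$$
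Thus $w>0$ on $S_\infty\cup B$, and $\overline{D^-}$ cannot meet this set. This again contradicts Proposition 3.3. $\square$

## 6. The set of waves of finite depth

### 6.1. Proof of Theorem 1.3(1)

Write $h(x,p)=\hat h(x/L,p)$, where $\hat h\in C^{3,\beta}$ is even, $2$-periodic and constant on the bottom. Consider the real-analytic map
$$(\hat h,L)\mapsto\Big(\operatorname{div}\nabla\Phi(\nabla h)+f(-p),\ \ \big(\Phi_{\xi_2}(\nabla h)-\tfrac12h\big)\big|_{p=0},\ \ \hat h(0,0),\ \ \hat h(1,0)\Big)$$
into $C^{1,\beta}\times C^{2,\beta}\times\mathbb R^2$. Its derivative is Fredholm of index zero. Indeed, it is an oblique–Dirichlet problem with two extra unknowns, $d$ and $L$, and two extra conditions.

We show that the derivative is injective at a regular Stokes wave. Let $(\dot h,\dot L)$ lie in the kernel, with $\dot L\le0$. Set
$$w=\dot h(x/L,p)-\frac{\dot L}{L}\,x\,h_x,\qquad \tilde w=w+\dot L\,h_x .$$
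Both functions solve (2.2) with $A=D^2\Phi(\nabla h)$ and the same $b$. The first is even about $x=0$, and the second is even about $x=L$. They satisfy (5.1).

The only nonlinear ingredient in Sections 3 and 5 was Lemma 3.1(2), and we replace its proof as follows. The function $-h_x$ is a positive solution in $(0,L)\times(-m,0]$, and it vanishes on the sides and the bottom. So the quadratic form of (2.2) is nonnegative on functions vanishing there, and it is zero only on multiples of $h_x$. A nodal domain $D$ violating Lemma 3.1(2) would give a nonzero function $wI_D$ on which the form is zero. This function vanishes near the bottom, so it is not a multiple of $h_x$.

The proof of Theorem 1.1 now shows that $w\equiv0$ or $\tilde w\equiv0$. The other function equals $\pm\dot Lh_x$, which is odd about the line where that function must be even. Hence $\dot L=0$ and $\dot h=0$.

By the analytic inverse function theorem, all nearby pairs $(q_c,q_t)$ are attained by an analytic family of solutions. Hopf's lemma and Serrin's corner lemma, applied to $h_x$ as in [CS1], give
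$$\eta'<0\ \text{ on }(0,L),\qquad \eta''(0)<0<\eta''(L).$$
These conditions are open, so the nearby solutions are Stokes waves. Theorem 1.1 shows that there are no others. $\square$

### 6.2. Two estimates for irrotational waves

Let $f=0$, and consider a regular Stokes wave in finite depth or deep water. Parametrize the surface by the velocity potential $s$, with $s=0$ at the crest. Let $q$ be the speed and $\vartheta$ the downward inclination, and put $N=\frac23q^3$. Differentiating $q^2=-y$ gives the first of the relations

$$
N'=\sin\vartheta,\qquad \vartheta'<\frac{\cos\vartheta}{3N}.\tag{6.1}
$$

The second is the classical Taylor sign condition. To see it, note that the pressure $P=-\frac12(|\nabla\psi|^2+y)$ is superharmonic and vanishes on the surface. It satisfies $P_y=-\frac12$ on the bottom, and it tends to $+\infty$ at infinite depth. Hopf's lemma on the surface gives the inequality.

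By (6.1), the horizontal velocity $q\cos\vartheta$ increases from crest to trough. The maximum principle then gives

$$
q_c\le-\psi_y\le|\nabla\psi|\le q_t\quad\text{in }\Omega.\tag{6.2}
$$

Now let $m<\infty$ and $\mathcal R(q)=q^2+m/q$. This is the total head of the laminar flow with speed $q$. It decreases on $(0,q_*]$ and increases on $[q_*,\infty)$.

Compare $h$ with the linear function of $p$ that has the same values on the bottom and at the crest. Do the same at the trough. Hopf's lemma yields

$$
\mathcal R(q_t)<d<\mathcal R(q_c).\tag{6.3}
$$

Since $q_c<q_t$, it follows that $q_c<q_*$ and $q_t^2<\mathcal R(q_c)$.

For a regular solitary wave with speed $q_\infty>q_c$ at infinity, the comparison at the crest gives $\mathcal R(q_\infty)=d<\mathcal R(q_c)$. So again $q_c<q_*$.

### 6.3. Proof of Theorem 1.3(2)

Fix $q_c\in(0,q_*)$ and let
$$I=\{q_t:(q_c,q_t)\in\mathcal U\}\subset(q_c,\infty).$$
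This set is open by part (1), and bounded by (6.3). It is also nonempty. For each $k=\pi m/s_L>0$, where $s_L$ is the half-period of the potential, Keady and Norbury [KN] construct Stokes waves with every crest speed satisfying $0<q_c^3<q_*^3\tanh(k)/k$.

Let $\bar q>q_c$ be a boundary point of $I$. Take Stokes waves $h^n$ whose trough speeds tend to $\bar q$. We may assume that $d_n\to d$, and then $\mathcal R(\bar q)\le d$ by (6.3).

The functions $h^n$ are uniformly bounded in every $C^k$, with $h^n_p$ bounded below. Indeed, in the conformal strip, $\log q$ and $\vartheta$ are bounded harmonic conjugates. The relation $N'=\sin\vartheta$ bootstraps their regularity, and (6.2) controls the change of variables.

The slopes are bounded and the wave heights are bounded below, so $L_n$ is bounded below. If a subsequence of $L_n$ were bounded, its limit would be a Stokes wave and $\bar q$ would belong to the open set $I$. Hence $L_n\to\infty$.

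Choose $q'\in(q_c,\bar q)$ with $\mathcal R(q')\neq d$. Let $x_n\in(0,L_n)$ be the point where the surface speed equals $q'$. A subsequence of $h^n(\cdot+x_n)$ converges to a solution, which is not laminar because $\mathcal R(q')\ne d$.

Suppose that $x_n\to\infty$. The limit is then monotone for $x\le0$, and it tends at $-\infty$ to a laminar flow with speed $q_1\le q'$. By (M1), (M2) and Lemma 2.3, we have $q_1\ge q_*$. Therefore $\mathcal R(\bar q)>\mathcal R(q_1)=d$, which is a contradiction.

So $x_n$ is bounded, and a subsequence of $h^n$ converges to a solitary wave with crest speed $q_c$. Its speed at infinity satisfies $q_*\le q_\infty\le\bar q$, by Lemma 2.3. Also $\mathcal R(q_\infty)=d\ge\mathcal R(\bar q)$. Hence $q_\infty=\bar q$.

Taking $\bar q=\sup I$ proves that a solitary wave with crest speed $q_c$ exists. By Theorem 1.2 it is unique, so $I$ has exactly one boundary point above $q_c$. Therefore $I=(q_c,Q(q_c))$.

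For $q_c=0$, existence is due to Amick and Toland [AT], and uniqueness follows from Theorem 1.2. $\square$

## 7. Deep water and Nekrasov's equation

Scale a Stokes wave on deep water so that the potential has period $2\pi$. Let $\Lambda\sin ks=k\sin ks$, and write $\langle g\rangle=\frac1\pi\int_0^\pi g$. The inclination $\vartheta$ is odd and satisfies

$$
\Lambda\vartheta=\frac{\sin\vartheta}{3N}=\frac13(\log N)',\qquad N(s)=\frac1\mu+\int_0^s\sin\vartheta .\tag{7.1}
$$

This is equation (1.2). Its positive solutions correspond bijectively to Stokes waves modulo scaling [T2], and
$$(q_c/q_t)^3=N(0)/N(\pi).$$

**Lemma 7.1.** *Every positive solution with $\mu<\infty$ satisfies*
$$\Big\langle\frac{\cos\vartheta}{3N}\,(1-\cos s)\Big\rangle<1 .$$

*Proof.* The kernel of $\Lambda^{-1}$ is positive, and $\vartheta$ is a positive solution of $\Lambda\vartheta=\frac{\sin\vartheta}{3N\vartheta}\,\vartheta$. So the operator $\Lambda-\frac{\sin\vartheta}{3N\vartheta}$ is nonnegative on odd functions. Testing it with $\sin s$ gives
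$$1\ge\Big\langle\frac{\sin\vartheta}{\vartheta}\,\frac{1-\cos2s}{3N}\Big\rangle .$$

We have $1-\cos2s=2(1-\cos s)(1+\cos s)$. Integration by parts also gives
$$\Big\langle\frac{\cos s-\cos2s}{3N}\Big\rangle=\Big\langle\frac{\sin\vartheta}{3N^2}\,\sin s\,(1-\cos s)\Big\rangle .$$
Therefore
$$1\ge\Big\langle\frac{1-\cos s}{3N}\Big[1+\frac{\sin\vartheta\,\sin s}{N}-2(1+\cos s)\Big(1-\frac{\sin\vartheta}\vartheta\Big)\Big]\Big\rangle .$$
It remains to show that the bracket exceeds $\cos\vartheta$.

By (6.1), $\vartheta\le s/(3N(0))$ and $N\le N(0)+s$. Hence $N\vartheta\le s/3+\pi s/2<2s$. We also have
$$\frac{\sin\vartheta}{\vartheta}\ge\frac2\pi,\qquad \frac{\sin s}{s}\ge\frac{1+\cos s}2,\qquad 1-\cos\vartheta\ge\frac{4\vartheta^2}{\pi^2}.$$
Together these give
$$1-\cos\vartheta+\frac{\sin\vartheta\,\sin s}N\ge\Big(\frac2{\pi^2}+\frac1{2\pi}\Big)(1+\cos s)\,\vartheta^2>\frac13(1+\cos s)\,\vartheta^2 .$$
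Since $1-\sin\vartheta/\vartheta\le\vartheta^2/6$, the claim follows. $\square$

**Proposition 7.2 (Non-degeneracy).** *At every positive solution with $\mu<\infty$, the linearization of (7.1) for fixed $\mu$ has trivial kernel.*

*Proof.* Let $\chi$ be an odd function in the kernel. Put
$$n(s)=\int_0^s\chi\cos\vartheta,\qquad \sigma=\frac n{3N}.$$
Then $\Lambda\chi=\sigma'$ and $\sigma(0)=0$. Hence
$$\sigma=\sum_{k\ge1}\sigma_k(1-\cos ks),\qquad \chi=\sum_{k\ge1}\sigma_k\sin ks .$$
From the identity $\cot\frac s2\,(1-\cos ks)=\sin ks+2\sum_{j<k}\sin js$, we obtain
$$2\big\langle\sigma\chi\cot\tfrac s2\big\rangle=\Big(\sum_k\sigma_k\Big)^2=\langle\sigma\rangle^2 .$$

On the other hand,
$$2\sigma\chi=\frac{(n^2)'}{3N\cos\vartheta},$$
and $N\cos\vartheta$ is increasing by (6.1). We integrate by parts. There are no boundary terms, because $n=O(s^2)$ and $\cot\frac\pi2=0$. With $V=\cos\vartheta/(3N)$, we get
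$$\langle\sigma\rangle^2=-\Big\langle n^2\Big(\frac{\cot(s/2)}{3N\cos\vartheta}\Big)'\Big\rangle\ \ge\ \Big\langle\frac{\sigma^2}{V(1-\cos s)}\Big\rangle .$$

The Cauchy–Schwarz inequality gives
$$\langle\sigma\rangle^2\le\big\langle V(1-\cos s)\big\rangle\,\Big\langle\frac{\sigma^2}{V(1-\cos s)}\Big\rangle .$$
By Lemma 7.1, these two inequalities force $\sigma=0$. Hence $\chi=0$. $\square$

*Proof of Theorem 1.4.* **Step I.** Let $\kappa=q_c/q_t$. Two waves with the same $\kappa$ can be scaled to have the same crest and trough speeds. By Theorem 1.1, there is at most one wave for each $\kappa\in[0,1)$, up to scaling.

Testing (7.1) with $\sin s$ shows that every positive solution has $\mu>3$ and $N(\pi)\ge2/(3\pi)$. Thus $\kappa^3\le3\pi/(2\mu)$.

By [KN], a connected set of positive solutions bifurcates from $(\mu,\vartheta)=(3,0)$ and covers every $\mu\in(3,\infty)$. On this set $\kappa$ is continuous. It tends to $1$ at the bifurcation point and to $0$ as $\mu\to\infty$. So it takes every value in $(0,1)$. The value $\kappa=0$, that is $\mu=\infty$, is attained by [T1].

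**Step II.** Let $\mu(\kappa)$ be the parameter of the unique solution with ratio $\kappa\in(0,1)$. On odd $C^1$ functions, the linearization of (1.2) is the identity minus a compact operator. By Proposition 7.2, every positive solution therefore lies on a real-analytic arc of solutions parametrized by $\mu$.

Hopf's lemma gives $\vartheta\ge c\sin s$ for some $c>0$, so nearby solutions on the arc are positive. Along the arc, $\kappa$ is continuous, and it is injective by Step I. Hence it is strictly monotone.

It follows that $\mu(\kappa)$ is continuous and locally strictly monotone on $(0,1)$. By Step I, it is therefore a decreasing bijection onto $(3,\infty)$. $\square$
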